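\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,bbm,fullpage,hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\L}{\mathbb L}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbbm 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}{\mathfrak f}
\newcommand{\g}{\mathfrak g}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\be}{\mathbf e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\title{Differentiability of the limit shape for directed polymers at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

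\begin{abstract}
We study directed polymers on $\Z^{1+d}$ in an i.i.d.\ environment with an exponential moment, at any positive temperature and at zero temperature (last-passage percolation). We prove that the limit shape is continuously differentiable in the interior of its domain. For $d=1$ this holds for every environment. For $d\geq2$ it holds whenever the weights are semiconvex functions of Gaussian vectors, which covers Gaussian, exponential and uniform weights, and at the origin it holds for every environment. It follows that the quenched rate function of the endpoint is $C^1$ in these cases, that any non-zero drift makes the polymer ballistic, and that in $d=1$ Busemann limits exist in every direction.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
A directed polymer is a random walk whose paths are reweighted by the energy they collect in a random space-time environment. Its basic macroscopic quantity is the \emph{limit shape} $\g(v)$, the free energy per step of the paths with velocity $v$. At positive temperature $\g$ is an affine function of the quenched large deviation rate function of the endpoint. At zero temperature it is the shape function of last-passage percolation. Superadditivity shows that $\g$ exists and is concave, but it does not exclude corners.

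\smallskip In weak disorder one can say more. Along with his local limit theorem, Junk \cite{J23} showed that the rate function agrees with that of the simple random walk near the origin, provided that the normalized partition function is bounded in $L^p$ for some $p>1+2/d$. The local limit theorem has since been extended to the whole weak disorder phase \cite{JL26}. These results rest on a comparison with the simple random walk. No such comparison is available in strong disorder, which in $d\leq2$ means at any temperature.

\smallskip It is a long-standing conjecture that $\g$ is nevertheless differentiable. This is a standing hypothesis in the theory of Busemann functions, infinite geodesics and Gibbs measures for planar models \cite{GRS17,JR20}. It has been verified in exactly solvable cases \cite{R81,S12}, and by Bakhtin and Dow \cite{BD23} for polymers in continuous space, where the environment can be sheared. For the related model of undirected planar first-passage percolation, differentiability is known at the edge of the percolation cone \cite{AD13}, and the recent preprint \cite{OAI26} proves it in all directions for Gamma weights. That is the closest result to ours, and neither implies the other. Independence has to play a role in any proof, since stationary first-passage models can have corners \cite{HM95}.

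\smallskip We prove the conjecture in $d=1$ for all environments with an exponential moment, and in every dimension for a class of environments that contains the Gaussian one. There is no restriction on the temperature.

\subsection{Definition of the model}
Let $\L\coloneqq\{(t,x)\in\Z\times\Z^d\colon t+|x|_1\text{ is even}\}$, which is a group, and write $t(z)$ for the time coordinate of $z\in\L$. A \emph{path} is a sequence $\pi=(\pi_0,\dots,\pi_n)$ in $\L$ with steps $(1,\pm\be_i)$. A point $(t,x)\in\L$ is \emph{reachable} if $|x|_1\leq t$. The environment $(\omega_u)_{u\in\L}$ is i.i.d., and throughout the paper
\begin{equation}\label{eq:exp}
\E\big[e^{a|\omega_0|}\big]<\infty\qquad\text{for some }a>0.
\end{equation}
Fix an inverse temperature $\beta\in(0,\infty]$. For a finite family of numbers, set
\[
\bigoplus_i\alpha_i\coloneqq\beta^{-1}\log\sum_ie^{\beta\alpha_i}\quad\text{if }\beta<\infty,\qquad\bigoplus_i\alpha_i\coloneqq\max_i\alpha_i\quad\text{if }\beta=\infty.
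\]
The empty family gives $-\infty$, and $\beta^{-1}=0$ if $\beta=\infty$. The energy of a path and the point-to-point free energy are
\[
H(\pi)\coloneqq\sum_{i=1}^n\omega_{\pi_i},\qquad G(u,u')\coloneqq\bigoplus_{\pi\colon u\to u'}H(\pi).
\]
Let $\mathcal U\coloneqq\{v\in\R^d\colon|v|_1\leq1\}$. The following is the shape theorem; see \cite{M04} for $\beta=\infty$ and \cite{RS14,JNR22} for $\beta<\infty$.

\begin{thmx}\label{thmx:shape}
There is a continuous concave function $\g\colon\mathcal U\to\R$ such that, almost surely,
\[
\lim_{n\to\infty}\ \max_{x\colon(n,x)\text{ reachable}}\big|n^{-1}G(0,(n,x))-\g(x/n)\big|=0.
\]
\end{thmx}

By \eqref{eq:exp}, the maximum of $n^{-1}\sum_{i=1}^n|\omega_{\pi_i}|$ over all paths from the origin is bounded in $L^2$, so the convergence also holds in $L^1$. Superadditivity gives $\E[G(0,(n,x))]\leq n\g(x/n)$. The free energy with drift $h\in\R^d$ is
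\[
\f(h)\coloneqq\lim_{n\to\infty}\frac1n\bigoplus_x\big(G(0,(n,x))+h\cdot x\big)=\max_{v\in\mathcal U}\big(\g(v)+h\cdot v\big).
\]
For $\beta<\infty$, the polymer measure $\mu_{\omega,n}^{\beta,h}$ gives a path $\pi$ from $0$ to $(n,X_n)$ a probability proportional to $e^{\beta(H(\pi)+h\cdot X_n)}$. By Theorem~\ref{thmx:shape}, the law of $X_n/n$ under $\mu^{\beta,0}_{\omega,n}$ almost surely satisfies a large deviation principle with rate function $I^\beta\coloneqq\beta(\f(0)-\g)$.

\subsection{Statement of the main result}
In higher dimensions we use the following condition:
\begin{equation}\label{eq:S}\tag{SC}
\begin{gathered}
\omega_0\text{ has the law of }\psi(\xi),\text{ where $\xi$ is a standard Gaussian vector}\\
\text{and }\psi+\tfrac K2|\cdot|^2\text{ is convex for some }K\geq0.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:exp}, let $\beta\in(0,\infty]$ and let $|v|_1<1$. Then $\g$ is differentiable at $v$ in each of the following cases:
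\begin{enumerate}
\item[(i)] $d=1$;
\item[(ii)] $d\geq1$ and $v=0$;
\item[(iii)] $d\geq1$ and \eqref{eq:S} holds.
\end{enumerate}
\end{theorem}

Since $\g$ is concave, in cases (i) and (iii) it is therefore $C^1$ in the interior of $\mathcal U$. Case (i) with $\beta=\infty$ is the corner growth model with general weights.

\subsection{Strategy of the proof of Theorem~\ref{thm:main}}
Suppose that $\g$ has a corner at $v$. Then a whole segment of drifts produces the velocity $v$. For the drift in the middle of the segment, a sideways displacement has a cost proportional to its length. For a drift at the end of the segment, a displacement in one direction has a cost that is an arbitrarily small multiple of its length. We show that these two facts are incompatible.

\smallskip Normalize the free energy per step to be zero. Informally, a \emph{gain of size $b$} is a family of paths that has free energy at least $b$ and stays in a strip of width $O(b)$. Let $L(b)$ be the longest time that the polymer can spend in a strip of width $b$ at cost $b$.

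\smallskip Cheap displacements let the polymer try many disjoint strips. It can also choose among many times at which to leave its current strip. So if gains were common, the free energy would be positive. In Section~\ref{sec:rare} we deduce that, for every constant $A$, the waiting time for a gain of size $b$ is at least $L(Ab)$. The use of the choice of times is modelled on the Landau--Peierls argument against phase coexistence in one dimension. It allows us to do without any lower bound on the fluctuations.

\smallskip In Section~\ref{sec:dec} we prove a bound in the opposite direction. We cut each path when it leaves the region that can be reached at cost $O(b)$. As sideways displacement is expensive, the pieces stay in strips of width $O(b)$. Most pieces lose energy, so others must make up for it, and a union bound shows that gains cannot be too rare. Skeleton arguments of this kind are classical, see Alexander \cite{A97}. Here we cannot afford a union bound over all endpoints. We therefore group the endpoints into cells, which in case (iii) come from Ruzsa's covering argument \cite[Chapter~2]{TV06}. The loss is then only a ratio of two volumes at comparable scales. In Section~\ref{sec:main} these ratios telescope over dyadic scales, which gives the contradiction.

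\subsection{Discussion of the assumption on the environment}
Condition \eqref{eq:S} holds for Gaussian weights. It holds for exponential and chi-squared weights, which are quadratic forms in Gaussians. It also holds for every law on a compact interval whose density is $C^1$ and bounded away from zero, because the quantile function composed with the normal distribution function then has a bounded second derivative.

\smallskip We use \eqref{eq:S} only once, through Lemma~\ref{lem:convex}. That lemma says that a free energy which can exceed its typical value by a certain amount can exceed it by a multiple of that amount, with only polynomially smaller probability. It fails for general functions of Bernoulli variables. For $d\geq2$, $v\neq0$ and laws outside \eqref{eq:S}, the conjecture is thus not settled here. Our argument also gives no modulus of continuity for $\nabla\g$.

\subsection{Consequences of the main result}

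\subsubsection{The rate function and the free energy}
\begin{corollary}\label{cor:rate}
Let $\beta<\infty$, and assume that $d=1$ or that \eqref{eq:S} holds. Then $I^\beta$ is continuously differentiable in the interior of $\mathcal U$, and $\f$ is strictly convex on $\R^d$.
\end{corollary}

\subsubsection{Response to small drifts}
No amount of disorder can hold the polymer against a drift.
\begin{corollary}\label{cor:drift}
Let $d\geq1$, $\beta<\infty$ and $h\neq0$. Then $\f(h)>\f(0)$, and there is $\delta>0$ such that, almost surely,
\[
\limsup_{n\to\infty}\frac1n\log\mu^{\beta,h}_{\omega,n}\big(|X_n|\leq\delta n\big)<0.
\]
\end{corollary}

\subsubsection{Ratios of point-to-point partition functions}
The local limit theorem describes ratios of point-to-point partition functions in weak disorder. In $d=1$ we obtain their convergence in strong disorder.
\begin{corollary}\label{cor:busemann}
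Let $d=1$ and assume that $\omega_0$ is not constant. If $\beta=\infty$, assume also that it is bounded from below. Fix $v\in(-1,1)$. Almost surely, for all $u,u'\in\L$ and all sequences $(n,x_n)\in\L$ with $x_n/n\to v$, the limit
\[
\lim_{n\to\infty}\big(G(u,(n,x_n))-G(u',(n,x_n))\big)
\]
exists and does not depend on the sequence.
\end{corollary}

\section{Auxiliary results}\label{sec:aux}

Until the end of Section~\ref{sec:main}, we fix one of the cases of Theorem~\ref{thm:main} and assume that $\g$ is \emph{not} differentiable at $v$. Then
\[
\mathcal H\coloneqq\{h\in\R^d\colon\f(h)=\g(v)+h\cdot v\},
\]
which is the negative of the superdifferential at $v$, is a compact convex set with more than one point. We choose $h_0\in\mathcal H$ and a finite set $\mathcal E=-\mathcal E$ of vectors of common length $\sigma>0$ such that
\begin{equation}\label{eq:E}
h_0+e\in\mathcal H\quad\text{and}\quad h_0+se\notin\mathcal H\qquad\text{for all }e\in\mathcal E,\ s>1.
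\end{equation}
In cases (i) and (iii), we take a line that meets $\mathcal H$ in a non-degenerate segment $[h_0-e,h_0+e]$ and set $\mathcal E=\{\pm e\}$. In case (ii), $\mathcal H$ is invariant under permutations and sign changes of the coordinates, so we can take $h_0=0$ and $\mathcal E=\{\pm\sigma\be_1,\dots,\pm\sigma\be_d\}$. Define
\[
\varphi_e(t,x)\coloneqq e\cdot(x-tv),\qquad\|z\|\coloneqq\max_{e\in\mathcal E}\varphi_e(z).
\]
Then $\|\cdot\|$ is a seminorm. In cases (i) and (ii) it equals $\sigma|x-tv|_\infty$. Constants may depend on the model, on $v$ and on these choices.

\smallskip The \emph{value} of a family of paths from $u$ to $u'=u+(t,x)$ is
\[
\bigoplus_\pi H(\pi)+h_0\cdot x-t\f(h_0).
\]
Let $F(u,u')$ be the value of all paths from $u$ to $u'$, and let $F_W(u,u')$ be the value of those with $\|\pi_i-u\|\leq W$ for all $i$. Both depend only on the weights at times in $(t(u),t(u')]$, and
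\begin{equation}\label{eq:super}
F_{W+W'}(u,u'')\geq F_W(u,u')+F_{W'}(u',u'').
\end{equation}
We write $F(z)=F(0,z)$, $F_W(z)=F_W(0,z)$ and $\alpha_-=\max(-\alpha,0)$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] For reachable $z$ we have $\E[F(z)]\leq-\|z\|$. Moreover,
\[
\bigoplus_{t(z)=n}F(z)=o(n)\ \text{ a.s.},\qquad\E\Big[\max_{t(z)\leq n}\big(F(z)+\|z\|\big)\Big]=o(n).
\]
\item[(ii)] For $e\in\mathcal E$ and $\eps>0$, there is a reachable $z$ with $\varphi_e(z)>0$ and $\E[F(z)]+\varphi_e(z)\geq-\eps\varphi_e(z)$.
\item[(iii)] There are $y\in\L$ and $\delta>0$ with $\P(F(y)+\|y\|\geq\delta)>0$.
\item[(iv)] There is $C_0\geq1$ such that every step has seminorm at most $C_0$, and $\E[F(z)_-]\leq C_0t(z)/2$ for all reachable $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Part (i)} follows from Theorem~\ref{thmx:shape} and the remarks after it, because $\f(h_0+e)=\f(h_0)+e\cdot v$.

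\smallskip\textbf{Part (ii)}: Let $h=h_0+(1+\eps)e$. By \eqref{eq:E}, there is $v'$ with $\g(v')+h\cdot v'>\g(v)+h\cdot v$. For a distant reachable $z$ with velocity close to $v'$, we get $\E[F(z)]+(1+\eps)\varphi_e(z)>0$. Part (i) then forces $\varphi_e(z)>0$.

\smallskip\textbf{Part (iii)}: Otherwise $F(y)+\|y\|\leq0$ almost surely for every $y$. Then $\bar\omega\coloneqq\operatorname{ess\,sup}\omega_0$ is finite, and by continuity the same inequality holds in the constant environment $\bar\omega$. The limit shape of that environment is $\bar\g=\bar\omega+\beta^{-1}(\log(2d)-I^0)$, where $I^0$ is the rate function of the simple random walk. Hence
\[
\bar\g(v')\leq\g(v)-(h_0+e)\cdot(v'-v)\qquad\text{for all }v'\in\mathcal U,\ e\in\mathcal E.
\]
As $\bar\g(v)\geq\g(v)$, the function $\bar\g$ has two distinct supergradients at $v$. But $I^0$ is differentiable at $v$.

\smallskip\textbf{Part (iv)} follows by bounding $F(z)$ from below by the value of one path.
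\end{proof}

For finite sets $U,U'\subseteq\L$, let
\[
E_W(U,U',\alpha)\coloneqq\{F_W(u,u')\geq\alpha\text{ for some }u\in U,\ u'\in U'\}.
\]
We call such a pair $(u,u')$ a \emph{witness}. The next lemma replaces the two sets by two points at no cost in their cardinalities.

\begin{lemma}\label{lem:ext}
Let $o,o'\in\L$ and $r,q>0$. Suppose that $\P(F_r(o,u)\geq-r)\geq q$ for all $u\in U$ and that $\P(F_r(u',o')\geq-r)\geq q$ for all $u'\in U'$. Then
\[
\P\big(F_{W+2r}(o,o')\geq\alpha-2r\big)\geq q^2\,\P\big(E_W(U,U',\alpha)\big).
\]
\end{lemma}

\begin{proof}
List $U$ in order of decreasing time. The event that $u$ is the first point in the list to belong to a witness depends only on the weights after time $t(u)$. It is thus independent of $F_r(o,u)$, and \eqref{eq:super} gives
\[
\P\big(E_{W+r}(\{o\},U',\alpha-r)\big)\geq q\,\P\big(E_W(U,U',\alpha)\big).
\]
Now list $U'$ in order of increasing time and repeat the argument.
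\end{proof}

\section{An upper bound on the probability of a gain}\label{sec:rare}

For $R,q>0$, define
\[
L(R,q)\coloneqq\sup\big\{t(z)\colon\P(F_R(z)\geq-R)\geq q\big\},
\]
which is non-decreasing in $R$ and non-increasing in $q$.

\begin{proposition}\label{prop:rare}
For every $A\geq1$ there is $b_0$ such that, for all $b\geq b_0$ and all reachable $y$,
\[
L(Ab,1/A)\ \P\big(F_{Ab}(y)+\|y\|\geq b\big)\leq t(y).
\]
\end{proposition}

Here $\infty\cdot0=0$. Fix $e\in\mathcal E$ and write $\varphi=\varphi_e$. The \emph{tilted value} of a family of paths from $u$ to $u'$ is its value plus $\varphi(u'-u)$. Let $F^+_w(u,u')$ be the tilted value of the paths with $|\varphi(\pi_i-u)|\leq w$ for all $i$. Thus $F_w^+(z)\geq F_w(z)+\varphi(z)$.

\begin{lemma}\label{lem:move}
For every $\eps>0$ there is $C_\eps$ such that, for all $w\geq C_\eps$, there is a reachable $\eta$ with $5w\leq\varphi(\eta)\leq6w$, $t(\eta)\leq C_\eps w$ and $\E[M(0)_-]\leq\eps w$. Here $M(u)$ is the tilted value of the paths from $u$ to $u+\eta$ with $-w\leq\varphi(\pi_i-u)\leq\varphi(\eta)+w$ for all $i$.
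\end{lemma}

\begin{proof}
Take $z$ from Lemma~\ref{lem:basic}(ii) with $\eps/12$ in place of $\eps$, and let $\eta=mz$ with $m=\lceil5w/\varphi(z)\rceil$. For large $w$, the paths through $z,2z,\dots,mz$ satisfy the constraint. So $M(0)$ is bounded from below by a sum of $m$ i.i.d.\ square integrable variables, and this sum has mean at least $-\eps w/2$. Hence $\E[M(0)_-]\leq\eps w/2+O(\sqrt w)$.
\end{proof}

We call the paths counted in $M(u)$ a \emph{move}. We first use moves to search through disjoint strips.

\begin{lemma}\label{lem:strips}
For every $A\geq1$ there is $b_0$ such that $\P(F^+_{Ab}(y)\geq b)\leq1/A$ for all $b\geq b_0$ and all $y\in\L$.
\end{lemma}

\begin{proof}
Let $w=Ab$ and take $\eta$ from Lemma~\ref{lem:move} with $\eps=1/(4A^2)$. Suppose that the bound fails for some $y$. Then $|\varphi(y)|\leq w$. Set $u_0=0$ and
\[
\chi_i\coloneqq\1_{F^+_w(u_i,u_i+y)\geq b},\qquad u_{i+1}\coloneqq u_i+\chi_iy+\eta.
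\]
Since $\varphi(u_{i+1})\geq\varphi(u_i)+4w$, the event $\{u_i=u\}$ depends only on the weights in $\{\varphi\leq\varphi(u)-3w\}$. The variables $F_w^+(u,u+y)$, $M(u)$ and $M(u+y)$ depend only on the weights in $\{\varphi\geq\varphi(u)-2w\}$. By superadditivity and this independence,
\[
\E\big[F(u_J)+\varphi(u_J)\big]\geq\sum_{i<J}\E\big[\chi_ib-M(u_i)_--M(u_i+y)_-\big]\geq J\Big(\frac bA-2\eps w\Big)=\frac{Jb}{2A}.
\]
As $t(u_J)\leq J(t(y)+t(\eta))$, this contradicts Lemma~\ref{lem:basic}(i) when $J\to\infty$.
\end{proof}

Next we search through time as well.

\begin{proof}[Proof of Proposition~\ref{prop:rare}]
Choose $e\in\mathcal E$ with $\varphi(y)=\|y\|\geq0$. Since $\mathcal E$ is finite, the thresholds below are uniform in this choice. Put $w=Ab$, $k=\lceil2A\rceil+3$ and $p=\P(F^+_w(y)\geq b)$. If the claim fails, then $t(y)\geq1$, $\varphi(y)\leq w$, and there is $z$ with
\[
\P\big(F_w^+(z)\geq-2w\big)\geq1/A,\qquad p\,t(z)>t(y).
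\]
For large $b$, Lemma~\ref{lem:strips} with $2k$ in place of $A$ gives $p\leq1/(2k)$. Hence $m\coloneqq\lfloor t(z)/(kt(y))\rfloor$ satisfies
\begin{equation}\label{eq:mp}
mp\geq1/(2k).
\end{equation}
Take $\eta$ from Lemma~\ref{lem:move} with $\eps=1/(4kA)$, and let $\zeta\coloneqq y+2\eta$. We will insert $k$ gains into a path from $0$ to $z$ and obtain a contradiction to Lemma~\ref{lem:strips}.

\smallskip\textbf{Step 1: the families of paths.} Let $\bs=(s_1,\dots,s_k)$ range over the $m^k$ vectors with
\[
s_j\in\big\{((j-1)m+i)\,t(y)\colon0\leq i<m\big\},
\]
and put $s_0=0$ and $s_{k+1}=t(z)$. Define an i.i.d.\ environment $\omega^\bs$ by
\[
\omega^\bs_u\coloneqq\omega_{u+j\zeta}\qquad\text{if }s_j<t(u)\leq s_{j+1},\quad j=0,\dots,k.
\]
Let $Y^\bs$ be $F_w^+(z)$ computed in $\omega^\bs$. Let $\nu^\bs$ be the law of the points $\bu=(u_1,\dots,u_k)$ visited at the times $\bs$, under the Gibbs measure on the paths counted in $Y^\bs$. If $\beta=\infty$, this measure is the point mass at the first maximizer in a fixed order.

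Given $\bs$ and $\bu$, take a path counted in $Y^\bs$ that passes through $\bu$, and translate its part between the times $s_j$ and $s_{j+1}$ by $j\zeta$. This leaves a gap from $a_j\coloneqq u_j+(j-1)\zeta$ to $a_j+\zeta$ for each $j=1,\dots,k$. Fill the gap with a move, then a path counted in $F^+_w(a_j+\eta,a_j+\eta+y)$, and then another move. Let $\Pi(\bs,\bu)$ be the family of all paths from $0$ to $z+k\zeta$ obtained in this way. They all satisfy $|\varphi(\pi_i)|\leq(13k+2)w$.

A given path belongs to at most $t(\eta)^k$ of these families. Indeed, $\varphi$ first exceeds $(j-1)\varphi(\zeta)+3w$ during the first move in the $j$-th gap. This leaves at most $t(\eta)$ possibilities for $s_j$, and the path and $\bs$ together determine $\bu$.

\smallskip\textbf{Step 2: a second moment estimate.} Let
\[
\mathcal A_j(u_j)\coloneqq\big\{F^+_w(a_j+\eta,a_j+\eta+y)\geq b\big\},
\]
and let $\mathcal M(\bu)$ be the event that the tilted values of the $2k$ moves sum to at least $-b$. By Markov's inequality, $\P(\mathcal M(\bu))\geq1/2$. Define
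\[
S\coloneqq\sum_{\bs,\bu}\nu^\bs(\bu)\1_{Y^\bs\geq-2w}\1_{\mathcal M(\bu)}\prod_{j=1}^k\1_{\mathcal A_j(u_j)}\ \leq\ S'\coloneqq\sum_{\bs,\bu}\nu^\bs(\bu)\prod_{j=1}^k\1_{\mathcal A_j(u_j)}.
\]
For fixed $\bs$ and $\bu$, the environment $\omega^\bs$, the moves and the events $\mathcal A_j(u_j)$ involve disjoint sets of times. Therefore $\E[S]\geq(mp)^k/(2A)$.

All the measures $\nu^\bs$ depend only on the weights in the strips $\{|\varphi-j\varphi(\zeta)|\leq w\}$, $0\leq j\leq k$. The event $\mathcal A_j(u_j)$ depends only on the weights in the strip
\[
\big\{|\varphi-(j-1)\varphi(\zeta)-\varphi(\eta)|\leq2w\big\}.
\]
These $2k+1$ strips are disjoint, because $\varphi(\eta)\geq5w$ and $\varphi(y)\geq0$. Moreover, if $s_j\neq s_j'$, then $\mathcal A_j(u_j)$ and $\mathcal A_j(u_j')$ involve disjoint sets of times. Conditioning on the first $k+1$ strips and using \eqref{eq:mp}, we get
\[
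\E[(S')^2]\leq\sum_{\bs,\bs'}\prod_{j=1}^k\big(p^2\1_{s_j\neq s_j'}+p\1_{s_j=s_j'}\big)\leq(m^2p^2+mp)^k\leq(1+2k)^k(mp)^{2k}.
\]
By the Paley--Zygmund inequality and \eqref{eq:mp}, there is $\kappa>0$, depending only on $A$, with $\P(S\geq\kappa)\geq\kappa$.

\smallskip\textbf{Step 3: conclusion.} If $(\bs,\bu)$ contributes a non-zero term to $S$, then the tilted value of $\Pi(\bs,\bu)$ is at least
\[
\beta^{-1}\log\nu^\bs(\bu)-2w+kb-b\geq\beta^{-1}\log\nu^\bs(\bu)+2b.
\]
Summing over the families and using Step 1, we find on $\{S\geq\kappa\}$ that
\[
F^+_{(13k+2)Ab}(z+k\zeta)\geq2b-\beta^{-1}\log\big(t(\eta)^k/\kappa\big).
\]
Since $t(\eta)=O(b)$, the right-hand side is at least $b$ for large $b$. This contradicts Lemma~\ref{lem:strips} with the constant $\max((13k+2)A,2/\kappa)$.
\end{proof}

\begin{lemma}\label{lem:subexp}
For every $q>0$, $L(R,q)$ is finite and at most $e^{o(R)}$ as $R\to\infty$.
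\end{lemma}

\begin{proof}
Take $y$ and $\delta$ from Lemma~\ref{lem:basic}(iii), and let $p=\P(F(y)+\|y\|\geq\delta)$. Fix $A\geq\max(1,1/q,C_0t(y)/\delta)$. By \eqref{eq:super},
\[
\P\big(F_{Am\delta}(my)+\|my\|\geq m\delta\big)\geq p^m.
\]
Proposition~\ref{prop:rare} gives $L(Am\delta,q)\leq mt(y)p^{-m}$ for large $m$. Thus $\limsup_RR^{-1}\log L(R,q)\leq\log(1/p)/(A\delta)$, and $A$ is arbitrarily large.
\end{proof}

\section{The decomposition of paths}\label{sec:dec}

This section proves the opposite bound.

\begin{proposition}\label{prop:common}
There are a constant $C\geq2$ and non-decreasing functions $\ell$ and $V$ such that, for all large $R$,
\begin{equation}\label{eq:lV}
R/C\leq\ell(R)\leq L(CR,1/C),\qquad1\leq V(R)\leq\ell(R)^C,
\end{equation}
and such that for every large $b$ there is $y$ with $t(y)\leq C\ell(Cb)$ and
\begin{equation}\label{eq:common}
\P\big(F_{Cb}(y)+\|y\|\geq b\big)\geq\frac1C\Big(\frac{V(b/C)}{V(Cb)}\Big)^C.
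\end{equation}
\end{proposition}

All of these assertions remain true if $C$ is increased.

\subsection{Cutting rules}
A \emph{cutting rule} with parameters $b,W>0$ and $T\in\N$ divides each path of length $n\in T\N$ from the origin into consecutive \emph{pieces}, in a way that may depend on the environment. We require that a piece from $u$ to $u'$
\begin{itemize}
\item has length between $1$ and $T$,
\item stays in $\{\|\cdot-u\|\leq W\}$, and
\item has a penultimate point $u''$ with $F_W(u,u'')<b$.
\end{itemize}
The piece is \emph{poor} if $F_W(u,u')\leq-4b$. The number of pieces of a path is denoted by $J$, so that $J\geq n/T$.

\begin{lemma}\label{lem:poor}
There is $c>0$ such that the following holds for every cutting rule with $\log(2T+1)\leq cb$. With probability tending to one as $n\to\infty$, some path has at most $J/4$ poor pieces.
\end{lemma}

\begin{proof}
Let $\Gamma=(2T+1)^{d+1}$. There are at most $\Gamma^J$ possible sequences $(u_0,\dots,u_J)$ of cutting points. By \eqref{eq:exp} and a union bound, there is $C$ such that, with probability tending to one, all such sequences with $J\geq n/T$ satisfy $\sum_{i=1}^J|\omega_{u_i}|\leq CJ\log\Gamma$.

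The pieces from $u$ to $u'$ that meet the three requirements have total value at most $F_W(u,u')$. By decomposing over the penultimate point, their total value is also at most $b+|\omega_{u'}|+C$. So if a sequence of cutting points has more than $J/4$ poor pieces, then the paths cut along it have value at most
\[
-4b\cdot\tfrac J4+b\cdot\tfrac{3J}4+C'J\log\Gamma=-\tfrac{bJ}4+C'J\log\Gamma.
\]
If this is the case for every path, then summing over the sequences gives
\[
\bigoplus_{t(z)=n}F(z)\leq\max_{J\geq n/T}\Big(-\frac{bJ}4+C''J\log\Gamma\Big)+\beta^{-1}\log n\leq-\frac{bn}{8T}+\beta^{-1}\log n,
\]
provided that $c$ is small. By Lemma~\ref{lem:basic}(i), the probability of this tends to zero.
\end{proof}

Now suppose that $\L$ is partitioned into finite \emph{cells}, and that each cell $U$ has at most $N$ \emph{successors}, such that every piece starting in $U$ ends in a successor of $U$. Suppose further that some pieces are declared \emph{lucky}, and that there are deterministic numbers $\alpha(U,U')$ such that $F_W(u,u')\geq\alpha(U,U')$ for every lucky piece from $u\in U$ to $u'\in U'$.

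\begin{lemma}\label{lem:lucky}
Assume that, with probability tending to one, some path has at least $J/8$ lucky pieces. Then there are a cell $U$ and a successor $U'$ of $U$ with
\[
\P\big(E_W(U,U',\alpha(U,U'))\big)\geq(4N)^{-8}.
\]
\end{lemma}

\begin{proof}
Let $E_1,\dots,E_k$ be events of this form. The probability that they have witnesses $(u_i,u_i')$ with $t(u_i')\leq t(u_{i+1})$ for all $i$ is at most $\prod_i\P(E_i)$. To see this, let $\tau_0=-\infty$, and let $\tau_i$ be the smallest $t(u')$ among the witnesses $(u,u')$ of $E_i$ with $t(u)\geq\tau_{i-1}$. These are stopping times. Given the weights up to time $\tau_{i-1}<\infty$, the probability that $\tau_i<\infty$ is at most $\P(E_i)$.

For given $J$, there are at most $N^J$ sequences of cells and $2^J$ choices for the set of lucky pieces. If the conclusion fails, then the event in the assumption has probability at most
\[
\sum_{J\geq n/T}(2N)^J(4N)^{-J},
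\]
which tends to zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:common} in cases (i) and (ii)}
Here $\|(t,x)\|=\sigma|x-tv|_\infty$. Let $p_0\coloneqq\frac14\,2^{-4(9d+2)}$. Define $\ell(R)$ as the largest integer such that, for every $0\leq m\leq\ell(R)$, there is $z$ with
\[
t(z)=m\qquad\text{and}\qquad\P(F_R(z)\geq-R)\geq p_0.
\]
Let $V\coloneqq\ell$. By Lemma~\ref{lem:basic}(iv), $\lfloor R/C_0\rfloor\leq\ell(R)\leq L(R,p_0)$, which gives \eqref{eq:lV}.

Let $C_1=2d/(\sigma(1-|v|_1))$, $C_2=C_0(C_1+1)$ and $m(r)=\lceil C_1r\rceil$ for $r\geq1$. Every $z\in\L$ with $t(z)=m(r)$ and $\|z\|\leq2r$ is reachable, so Lemma~\ref{lem:basic}(iv) gives
\begin{equation}\label{eq:connect}
\P\big(F_{C_2r}(z)\geq-C_2r\big)\geq1/2.
\end{equation}
We will use the tubes
\[
Q^r_j\coloneqq\big\{(t,x)\in\L\colon\sigma(x-tv)\in rj+[0,r)^d\big\},\qquad j\in\Z^d.
\]
They have $\|\cdot\|$-diameter at most $r$, and for large $r$ they contain a point at every time.

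\smallskip\textbf{Step 1: the cutting rule.} Let $b$ be large, and set
\[
W=6b,\qquad C_3=6+3C_2,\qquad T=\ell(C_3b)+1-2m(b).
\]
Then $1\leq T\leq\ell(C_3b)$, and $\log T=o(b)$ by Lemma~\ref{lem:subexp}. A piece starting at $u$ ends at the first later point $u'$ such that
\[
F_W(u,u')\leq-4b,\qquad\text{or}\qquad F_W(u,u')+\|u'-u\|\geq b,\qquad\text{or}\qquad t(u')\in T\N.
\]
The earlier points $u''$ of the piece satisfy $F_W(u,u'')<b$ and $\|u''-u\|<5b$, so this is a cutting rule. Call a piece lucky if it is not poor and satisfies the second condition. Call it \emph{quiet} if it is neither poor nor lucky and starts at a multiple of $T$, in which case it has length $T$.

Every other piece directly follows a poor or a lucky one. By Lemma~\ref{lem:poor}, with probability tending to one, some path therefore has at least $J/4$ quiet pieces or at least $J/8$ lucky pieces.

\smallskip\textbf{Step 2: there are few quiet pieces.} Let $U$ be the slice of $Q_j^b$ at time $iT$ and $U'$ the slice of $Q^b_{j'}$ at time $(i+1)T$. Choose $o\in Q^b_j$ at time $iT-m(b)$ and $o'\in Q^b_{j'}$ at time $(i+1)T+m(b)$. Since $t(o'-o)=\ell(C_3b)+1$, the definition of $\ell$, Lemma~\ref{lem:ext} and \eqref{eq:connect} give
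\[
p_0>\P\big(F_{C_3b}(o,o')\geq-C_3b\big)\geq\tfrac14\P\big(E_W(U,U',-4b)\big).
\]
Consider a path with $J$ pieces, and record the index of the tube that it occupies at each multiple of $T$. In each coordinate, this sequence has at most $J$ increments and total variation at most $7J$. Hence there are at most $2^{9dJ}$ such sequences. There are at most $2^J$ choices for the time intervals that carry quiet pieces, and different intervals are independent. So the probability that some path has at least $J/4$ quiet pieces is at most
\[
\sum_{J\geq n/T}2^{(9d+1)J}(4p_0)^{J/4}=\sum_{J\geq n/T}2^{-J}\xrightarrow{n\to\infty}0.
\]
With probability tending to one, some path thus has at least $J/8$ lucky pieces.

\smallskip\textbf{Step 3: the lucky pieces.} Let $\rho=b/(4C_2+8)$ and $r=(C_2+1)\rho$. As cells we take the sets
\[
U=Q^\rho_j\cap\{i\ell(\rho)\leq t<(i+1)\ell(\rho)\}.
\]
Choose points $U^-,U^+\in Q_j^\rho$ at the times $i\ell(\rho)-m(\rho)$ and $(i+1)\ell(\rho)+m(\rho)$. Let $u\in U$. Each of $u-U^-$ and $U^+-u$ has time coordinate $m(\rho)+m'$ for some $0\leq m'\leq\ell(\rho)$. It can therefore be written as $z'+z''$, where $t(z')=m'$ and $z'$ is as in the definition of $\ell(\rho)$, while $t(z'')=m(\rho)$ and $\|z''\|\leq2\rho$. By \eqref{eq:connect},
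\[
\P\big(F_r(U^-,u)\geq-r\big)\geq p_0/2,\qquad\P\big(F_r(u,U^+)\geq-r\big)\geq p_0/2.
\]
Let the successors of $U$ be the cells that contain a point $u+z$ with $u\in U$, $0\leq t(z)\leq T$ and $\|z\|\leq W$. There are at most $N=C\ell(C_3b)/\ell(\rho)$ of them. For a successor $U'$, put $y=(U')^+-U^-$. Then $t(y)\leq C\ell(C_3b)$, and a lucky piece from $U$ to $U'$ satisfies
\[
F_W(u,u')\geq\alpha(U,U')\coloneqq b-\|y\|-2\rho.
\]
Since $2\rho+2r=b/2$, Lemmas~\ref{lem:lucky} and~\ref{lem:ext} provide such a $y$ with
\[
\P\big(F_{7b}(y)+\|y\|\geq b/2\big)\geq(p_0/2)^2(4N)^{-8}.
\]
This is \eqref{eq:common} with $b/2$ in place of $b$. \qed

\subsection{Proof of Proposition~\ref{prop:common} in case (iii)}
Now $\|\cdot\|$ controls only one spatial direction, and we have no information on the geometry in the others. We let the model choose the cells. Define
\[
B(R)\coloneqq\big\{z\in\L\colon\E[F_{2R}(z)_-]\leq R\big\},\qquad\ell(R)\coloneqq\sup_{z\in B(R)}t(z),\qquad V(R)\coloneqq|B(R)|.
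\]
These sets increase with $R$, contain $0$ and consist of reachable points. By \eqref{eq:super}, Markov's inequality and Lemma~\ref{lem:basic}(i),
\begin{equation}\label{eq:B}
B(R)+B(R')\subseteq B(R+R'),\qquad\P\big(F_{2R}(z)\geq-2R\big)\geq\tfrac12\ \text{ and }\ \|z\|\leq R\quad\text{for }z\in B(R).
\end{equation}
By Lemma~\ref{lem:basic}(iv), every reachable $z$ lies in $B(C_0t(z))$. Hence $\lfloor R/C_0\rfloor\leq\ell(R)\leq L(2R,1/2)$. Also $V\leq(2\ell+1)^{d+1}$, so \eqref{eq:lV} holds. By Lemma~\ref{lem:subexp}, $\log\ell(R)$ and $\log V(R)$ are $o(R)$.

\smallskip\textbf{Step 1: the cells.} Let $R$ be large and $\rho=R/1024$. Summing $|B(\rho)\cap(z-B(\rho))|$ over $z\in B(2\rho)$ gives $V(\rho)^2$. So there is $z_0\in B(2\rho)$ such that
\[
S\coloneqq B(\rho)\cap(z_0-B(\rho))\qquad\text{satisfies}\qquad|S|\geq V(\rho)^2/V(2\rho).
\]
Since $S=z_0-S$, the symmetric set $D\coloneqq S-S$ satisfies
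\begin{equation}\label{eq:D}
z_0+D=S+S\subseteq B(2\rho).
\end{equation}
Let $\mathcal N\subseteq\L$ be a maximal set for which the translates $o+S$, $o\in\mathcal N$, are disjoint. Then $\mathcal N+D=\L$, so we can partition $\L$ into cells $U_o\subseteq o+D$, $o\in\mathcal N$. By \eqref{eq:D},
\begin{equation}\label{eq:anchor}
u-(o-z_0)\in B(2\rho)\quad\text{and}\quad(o+z_0)-u\in B(2\rho)\qquad\text{for all }u\in U_o.
\end{equation}
Put $y(o,o')\coloneqq o'-o+2z_0$, and say that $U_{o'}$ is \emph{near} $U_o$ if $y(o,o')\in B(R)$. Every cell is near itself. By \eqref{eq:B} and \eqref{eq:anchor}, for $u\in U_o$ and $u'\in U_{o'}$,
\begin{equation}\label{eq:compare}
t(u'-u)\leq t(y(o,o')),\qquad\|u'-u\|\leq\|y(o,o')\|+4\rho.
\end{equation}

Let the successors of $U_o$ be the cells that can be entered in one step from a cell near $U_o$. If $U_{o'}$ is a successor, then $y(o,o')\in B(R)+D+D+B(C_0)$. By \eqref{eq:D},
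\[
y(o,o')+2z_0+S\subseteq B(R+5\rho+C_0)\subseteq B(2R).
\]
The sets on the left are disjoint for different $o'$. Consequently $t(y(o,o'))\leq\ell(2R)$ for every successor, and the number of successors is at most
\[
V(2R)/|S|\leq N\coloneqq\big(V(2R)/V(\rho)\big)^2.
\]

\smallskip\textbf{Step 2: the cutting rule.} Let $b=R/64$, $W=R+5\rho$ and $T=\ell(2R)$. A piece starting at $u\in U_o$ ends at the first later point $u'$ such that $F_W(u,u')\geq b$, or the cell of $u'$ is not near $U_o$, or $t(u')=n$. Each piece ends in a successor, and \eqref{eq:compare} shows that this is a cutting rule. Set
\[
\alpha(U_o,U_{o'})\coloneqq\begin{cases}b&\text{if $U_{o'}$ is near $U_o$,}\\-4b&\text{otherwise,}\end{cases}
\]
and call a piece lucky if $F_W(u,u')\geq\alpha(U_o,U_{o'})$. Every piece except possibly the last is poor or lucky. By Lemmas~\ref{lem:poor} and~\ref{lem:lucky}, there are a cell $U_o$ and a successor $U_{o'}$ for which $E_W(U_o,U_{o'},\alpha)$ has probability at least $(4N)^{-8}$, where $\alpha=\alpha(U_o,U_{o'})$.

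Apply Lemma~\ref{lem:ext} with the points $o-z_0$ and $o'+z_0$ and with $r=4\rho$ and $q=1/2$, which is allowed by \eqref{eq:B} and \eqref{eq:anchor}. Writing $y=y(o,o')$, we obtain
\begin{equation}\label{eq:almost}
\P\big(F_{2R}(y)\geq\alpha-8\rho\big)\geq p\coloneqq\tfrac14(4N)^{-8}.
\end{equation}

\smallskip\textbf{Step 3: conclusion.} If $U_{o'}$ is near $U_o$, then $\alpha-8\rho=R/128$. If it is not, then $\alpha-8\rho\geq-R/8$, and $y\notin B(R)$ means that $\E[F_{2R}(y)_-]>R$.

In the second case we use \eqref{eq:S}. Write $\omega_u=\psi(\xi_u)$, and let $\xi$ collect the $\xi_u$ over the finitely many sites on which $F_{2R}(y)$ depends. A path visits each site at most once, so $H(\pi)+\frac K2|\xi|^2$ is convex in $\xi$ for every $\pi$. Hence so is $F_{2R}(y)+\frac K2|\xi|^2$. Since $\log(1/p)=o(R)$, Lemma~\ref{lem:convex} and \eqref{eq:almost} give $\P(F_{2R}(y)\geq R/8)\geq(p/e)^{26}$.

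In both cases,
\[
\P\big(F_{2R}(y)\geq R/128\big)\geq(p/e)^{26},\qquad t(y)\leq\ell(2R).
\]
This gives \eqref{eq:common} with $R/128$ in place of $b$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We continue to assume that $\g$ is not differentiable at $v$. Take $\ell$, $V$ and $C$ from Proposition~\ref{prop:common}, where we may assume that $C=2^\kappa$ with $\kappa\in\N$. For large $k$, write $\Lambda_k=\log\ell(2^k)$ and $\Theta_k=\log V(2^k)$.

Fix an integer $j>\kappa+2\kappa(1+C^2)$ and let $A=2^{j+\kappa}$. For $b=2^k$, \eqref{eq:lV} gives $\ell(2^{k+j})\leq L(Ab,1/A)$. Apply Proposition~\ref{prop:rare} to the point $y$ from \eqref{eq:common}. For all $k\geq k_0$, we obtain
\[
\Lambda_{k+j}-\Lambda_{k+\kappa}\leq2\log C+C\big(\Theta_{k+\kappa}-\Theta_{k-\kappa}\big).
\]
Sum this over $k_0\leq k\leq n$. Both differences telescope, and both sequences are non-decreasing, so
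\[
(j-\kappa)\Lambda_{n+\kappa}\leq2\kappa n\log2+2\kappa C\,\Theta_{n+\kappa}+O(1)\qquad\text{as }n\to\infty.
\]
By \eqref{eq:lV}, $n\log2\leq\Lambda_{n+\kappa}$ and $\Theta_{n+\kappa}\leq C\Lambda_{n+\kappa}$. Dividing by $\Lambda_{n+\kappa}$, which tends to infinity, gives $j-\kappa\leq2\kappa(1+C^2)$. This contradicts the choice of $j$.
\end{proof}

\section{Proofs for the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
The claim on $I^\beta$ is immediate from Theorem~\ref{thm:main}. Suppose that $\f$ is affine on a non-degenerate segment with midpoint $h$, and let $v$ maximize $\g(v)+h\cdot v$. Then $v$ is also a maximizer for both endpoints of the segment, so $\g$ has two distinct supergradients at $v$. By Theorem~\ref{thm:main}, $|v|_1=1$. We show that this is impossible.

By symmetry we may assume that $v$ has non-negative coordinates. Choose $x_n\in\Z^d$ with non-negative coordinates, $|x_n|_1=n$ and $x_n/n\to v$. Paths to $(n,x_n)$ never step in direction $-\be_1$. Insert $k=\lfloor\eps n\rfloor$ such steps at prescribed times. This gives $\binom{n+k}k$ disjoint families of paths to $(n+k,x_n-k\be_1)$. By Jensen's inequality, each family has expected free energy at least $\E[G(0,(n,x_n))]+k\E[\omega_0]$. Hence
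\[
(n+k)\f(h)\geq\E[G(0,(n,x_n))]+k\E[\omega_0]+h\cdot(x_n-k\be_1)+\beta^{-1}\log\tbinom{n+k}{k}.
\]
Divide by $n$, let $n\to\infty$ and use $\f(h)=\g(v)+h\cdot v$. We get $\f(h)\geq\E[\omega_0]-h\cdot\be_1+\beta^{-1}\log(1/\eps)$, which is false for small $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:drift}]
By symmetry, concavity and Theorem~\ref{thm:main}(ii), $\f(0)=\g(0)$ and $\nabla\g(0)=0$. Thus $\g(sh)+s|h|^2>\g(0)$ for small $s>0$, and $\f(h)>\f(0)$. By continuity, there is $\delta>0$ with $\g(v)+h\cdot v\leq\f(h)-\delta$ for $|v|\leq\delta$. The claim follows from Theorem~\ref{thmx:shape}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:busemann}]
The conclusion is known under the stated assumptions on $\omega_0$, a finite moment of order greater than two, and the hypothesis that $\g$ is differentiable on $(-1,1)$. This is proved in \cite{GRS17} for $\beta=\infty$ and in \cite{JR20} for $\beta<\infty$. Theorem~\ref{thm:main}(i) verifies the hypothesis.
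\end{proof}

\appendix
\section{A tail estimate for semiconvex functions of Gaussian vectors}

For convex functions, an estimate of the following kind is a consequence of Ehrhard's inequality, as in \cite{PV18}. To allow semiconvex functions, we combine drifts in a stochastic control representation, a method that we take from Chen \cite{C23}.

Let $\mathsf B$ be a standard Brownian motion in $\R^m$. A \emph{control} is a progressively measurable process $\theta$ with $\mathcal I(\theta)\coloneqq\E\int_0^1|\theta_t|^2\,dt<\infty$. Write $\mathsf B^\theta\coloneqq\mathsf B_1+\int_0^1\theta_t\,dt$.

\begin{thmx}[Bou\'e--Dupuis \cite{BD98}]\label{thmx:BD}
For every bounded measurable $f\colon\R^m\to\R$,
\[
\log\E\big[e^{f(\mathsf B_1)}\big]=\sup_\theta\Big(\E\big[f(\mathsf B^\theta)\big]-\tfrac12\mathcal I(\theta)\Big).
\]
\end{thmx}

\begin{lemma}\label{lem:convex}
Let $\Psi\colon\R^m\to\R$ be such that $\Psi+\frac K2|\cdot|^2$ is convex, and let $\xi$ be a standard Gaussian vector in $\R^m$. Let $p\in(0,1]$ and $R>0$ satisfy $R\geq384K(1+\log(1/p))$. If
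\[
\E[\Psi(\xi)_-]>R\qquad\text{and}\qquad\P(\Psi(\xi)\geq-R/8)\geq p,
\]
then $\P(\Psi(\xi)\geq R/8)\geq(p/e)^{26}$.
\end{lemma}

\begin{proof}
Theorem~\ref{thmx:BD} has two consequences for a Borel set $E$.
\begin{enumerate}
\item[(a)] If $\P(\xi\in E)\geq e^{1-l}$, then some control has $\mathcal I(\theta)\leq2l$ and $\P(\mathsf B^\theta\in E)\geq9/10$. Indeed, with $f=10l\1_E$ we find $\theta$ such that $10l\,\P(\mathsf B^\theta\in E)-\frac12\mathcal I(\theta)\geq9l$.
\item[(b)] If $\P(\mathsf B^\theta\in E)\geq1/2$, then $\P(\xi\in E)\geq e^{-\mathcal I(\theta)-2}$. Indeed, $f=(\mathcal I(\theta)+2)\1_E$ gives $1+e^{\mathcal I(\theta)+2}\P(\xi\in E)\geq e$.
\end{enumerate}
There is $s\geq1$ with $\P(\Psi(\xi)\leq-sR/2)\geq e^{-s}$, since otherwise $\E[\Psi(\xi)_-]\leq\frac R2(1+e^{-1})$. Let $l=1+\log(1/p)$. By (a), there are controls with $\mathcal I(\theta)\leq2l$ and $\mathcal I(\theta')\leq4s$ such that each of the inequalities
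\[
\Psi(\mathsf B^\theta)\geq-R/8,\qquad\Psi(\mathsf B^{\theta'})\leq-sR/2
\]
holds with probability at least $9/10$. Set $\theta''=\theta+(\theta-\theta')/s$. Then $\mathcal I(\theta'')\leq16l+8\leq24l$, and
\[
\mathsf B^\theta=\frac s{s+1}\mathsf B^{\theta''}+\frac1{s+1}\mathsf B^{\theta'}.
\]
Semiconvexity gives
\[
\Psi(\mathsf B^{\theta''})\geq\frac{s+1}s\Psi(\mathsf B^\theta)-\frac1s\Psi(\mathsf B^{\theta'})-\frac Ks\big|\mathsf B^\theta-\mathsf B^{\theta'}\big|^2.
\]
The last term has mean at most $K(4l+8s)/s\leq12Kl$, so it is at most $48Kl\leq R/8$ with probability at least $3/4$. Thus, with probability at least $1/2$,
\[
\Psi(\mathsf B^{\theta''})\geq-R/4+R/2-R/8=R/8.
\]
By (b), $\P(\Psi(\xi)\geq R/8)\geq e^{-24l-2}\geq e^{-26l}$.
\end{proof}

\end{document}
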